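\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}

\title{Saari's conjecture for the spatial \(N\)-body problem\\ on an open set of masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
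For every \(N\) we find a nonempty open set of positive masses for which each solution of the Newtonian \(N\)-body problem in \(\R^3\) with constant moment of inertia is a relative equilibrium. The set contains the systems obtained from two bodies, whose mass ratio avoids finitely many values, by adding sufficiently small masses one after another. Nothing further is assumed about the solution. The proof continues a hypothetical counterexample to complex time and reduces it to a theorem on the spatial restricted problem over a differential field.
\end{abstract}

\section{Introduction}

This paper addresses the conjecture of \citet{Saari} for bodies of positive mass moving in space. The conjecture says that a solution of
\begin{equation}\label{eq:newton}
 \ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},
 \qquad q_i\in\R^3,\qquad \sum_i m_iq_i=0,
\end{equation}
whose moment of inertia \(I=\sum m_i|q_i|^2\) is constant must be a relative equilibrium. In \(\R^3\), a relative equilibrium is a planar central configuration rotating uniformly in its own plane.

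For three bodies, \citet{McCord} settled the planar case with equal masses. \citet{Moeckel05,Moeckel08} then treated all masses, first in the plane and later in every dimension. Recently \citet{MitraCao} gave a computer-assisted proof for four equal masses in the plane. For arbitrary \(N\) the conjecture is known for collinear motions \citep{DPS}, and analogues hold for generic vector fields \citep{SchmahStoica}. A general proof was announced in a preprint of \citet{Tibboel}. We have not been able to verify it and do not use it, and the later literature treats the conjecture as open.

A second line of work concerns a massless particle attracted by primaries in circular motion. \citet{RobertsMelanson} showed, for two primaries, that such a particle is at rest in the rotating frame if its amended potential is constant. \citet{Zhou} extended this to any number of primaries. Both results are planar, and neither applies once the particle has positive mass. Our main result does.

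\begin{theorem}\label{thm:main}
For every \(N\ge3\) there is a finite set \(\mathcal F_N\subset(0,\infty)\) with the following property. Let \(m_1,m_2>0\) with \(m_2/m_1\notin\mathcal F_N\). Choose \(m_3,\ldots,m_N>0\) one after another, each below a positive bound that depends only on \(N\) and on the masses already chosen. Then, for all masses in a neighborhood of \((m_1,\ldots,m_N)\), every solution of \eqref{eq:newton} in \(\R^3\) with constant moment of inertia is a relative equilibrium. One may take \(\mathcal F_4=\emptyset\).
\end{theorem}

Thus the conjecture holds on a nonempty open set of masses for every \(N\). As far as we know, it had not been established in \(\R^3\) for any choice of four or more positive masses. The theorem concerns all solutions. In particular, the bodies may form tight subsystems at widely different scales. We do not prove the conjecture for all masses.

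The proof adds one mass \(\eps\) at a time. The restricted problem alone cannot settle this step, for two reasons. Small oscillations of the heavy bodies may offset the contribution of the light body to the potential. Also, a counterexample may be so close to a rigid motion that its limit as \(\eps\to0\) carries no information.

We handle the second difficulty by following the solution in complex time, for a time of order \(\log(1/\eps)\), until some distance changes appreciably. We handle the first by a Noetherian argument, which confines the heavy oscillations to the solutions of a linear differential equation. What remains is a statement about the spatial restricted problem (Theorem~\ref{thm:restricted}): if a certain amended potential satisfies a linear differential equation over a differential field, then the particle's distances are algebraic over that field.

Several ingredients have clear sources. \citet{Zhou} studies the zeros of a distance on an algebraic curve, and Lemma~\ref{lem:zeros} is a spatial counterpart of his two endpoint calculations. Sorting cases by the dimension of an algebraic closure, and asking whether the flow crosses a divisor, follows \citet{MitraCao}. The use of scalar products as variables comes from \citet{AlbouyChenciner}. The ideal generated by successive derivatives is used as in \citet{FrancoiseYomdin}. Continuing central configurations by successive small masses goes back to \citet{Xia}.

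Section~\ref{sec:model} formulates the inductive statement, and Section~\ref{sec:static} verifies the conditions it imposes on central configurations. Section~\ref{sec:restricted} treats the restricted problem. Section~\ref{sec:clusters} shows that no distance can vary in the limits we need, and Section~\ref{sec:main} constructs a limit in which one does. Section~\ref{sec:scope} discusses the assumptions.

\section{Relative equilibria and the inductive statement}\label{sec:model}

\subsection{Systems of independent blocks}

Limits of \eqref{eq:newton} may split into groups that no longer interact. We therefore fix a partition of the bodies into \emph{blocks}. Each block obeys \eqref{eq:newton} by itself, with its own center of mass at the origin. A \emph{pair} always consists of two bodies in one block. The potential \(U=\sum m_im_j/r_{ij}\), the kinetic energy \(\cK\) and the moment of inertia \(I\) are summed over the blocks. We have
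\begin{equation}\label{eq:LJ}
 \tfrac12\ddot I=2\cK-U,\qquad \cK-U=\text{const}.
\end{equation}
So if \(I\) is constant, then \(U\) is constant and \(2\cK=U\). A real solution with constant \(U\) stays away from collisions and exists for all time.

A block is \emph{rigid} if its mutual distances are constant, and a solution is rigid if every block is. A real rigid block in \(\R^3\) with at least two bodies is a relative equilibrium \citep[Chap.~V]{Wintner}. If its angular velocity is \(\omega\), its configuration is planar and is a critical point of \(U+\frac12\omega^2I\). We call this central configuration \emph{nondegenerate} if the kernel of the planar Hessian consists of infinitesimal rotations.

We also use complex solutions and complex time. The dot product on \(\C^3\) is bilinear, and \(r_{ij}^2=(q_i-q_j)\cdot(q_i-q_j)\). The \(r_{ij}\) are continued from positive values. Identities \eqref{eq:LJ} remain valid.

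\subsection{The massless particle}

Let \(a_1,\ldots,a_k\) be a central configuration in the plane \(z=0\), rotating with angular velocity \(\omega\). For \(q=(x,y,z)\) let \(r_j\) be the distance to \(a_j\), and put
\[
 V=\sum_j\frac{m_j}{r_j},\qquad
 \Omega=V+\frac{\omega^2}2(x^2+y^2),\qquad
 G=V+\frac{\omega^2}2\,q\cdot q.
\]
With \(J(x,y,z)=(-y,x,0)\), the restricted problem and its Jacobi integral read
\begin{equation}\label{eq:restricted}
 \ddot q+2\omega J\dot q=\nabla\Omega,\qquad
 \dot q\cdot\dot q=2G-\omega^2z^2+\text{const}.
\end{equation}
The function \(G\) depends only on the \(r_j\). We allow \(k=1\), with \(a_1=0\) and any \(\omega\ne0\). Real critical points of \(\Omega\) lie in the plane \(z=0\), and ``Hessian'' will mean the Hessian in that plane.

\subsection{Conditions on the masses}

Two auxiliary notions are needed. First, let \(\cH_0=\{(h,h')\in\R^2:hh'\ne0\}\). Let \(\cH_{s+1}\) consist of the \((h,h')\in\cH_s\) such that
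\[
 (3h,h'-h)\in\cH_s\ \text{ if }h>0,\qquad
 (3h',h-h')\in\cH_s\ \text{ if }h'>0.
\]
By induction, \(\cH_s\) is a symmetric open cone. It contains all pairs with \(hh'<0\) and omits only finitely many rays of the positive quadrant.

Second, let \(Z\) index at least three primaries on a common circle or line, and put \(d_{ij}=|a_i-a_j|\). The matrix \((d_{ij}^2)_{i,j\in Z}\) has rank three, and its principal minors of order three are nonzero. So there are vectors \(v_j\in\C^3\), unique up to \(O(3,\C)\), with
\[
 v_i\cdot v_j=-d_{ij}^2/2,
\]
and any three of them are independent. A \emph{balance} is a solution \(\gamma\in\C^3\), \(\lambda\in\C\), \(\varrho_j\in\C\setminus\{0\}\) of
\begin{equation}\label{eq:balance}
 \varrho_j^2=2v_j\cdot\gamma,\qquad
 \sum_{j\in Z}\frac{m_j}{\varrho_j}=0,\qquad
 \sum_{j\in Z}\frac{m_jv_j}{\varrho_j^3}=\lambda\gamma.
\end{equation}
These equations imply \(\lambda\,\gamma\cdot\gamma=0\), so the last sum is a null vector. They therefore have no solution when \(|Z|=2\), since \(v_1\cdot v_2\neq0\). They clearly have none when \(|Z|=1\).

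Consider the following conditions on a vector of positive masses.
\begin{itemize}
\item[(A)] For every partition, each real solution with constant \(I\) is rigid.
\item[(B)] For every partition, each real rigid state has a complex neighborhood such that every solution starting in it with constant \(I\) is rigid.
\item[(C\(_s\))] Every planar central configuration of every subset of at least two bodies is nondegenerate and admits no balance. At each real critical point of its function \(\Omega\), the eigenvalues of the Hessian form a pair in \(\cH_s\).
\end{itemize}

\begin{theorem}[Adding a small mass]\label{thm:extension}
If \(m=(m_1,\ldots,m_n)\), \(n\ge2\), satisfies \textup{(A)}, \textup{(B)} and \textup{(C\(_0\))}, then all positive mass vectors close enough to \((m,0)\) satisfy \textup{(A)} and \textup{(B)}.
\end{theorem}

The added body will have index \(0\) and mass \(\eps\). The others are called \emph{heavy}.

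\section{Central configurations with one small mass}\label{sec:static}

\begin{lemma}\label{lem:compact}
Let the masses converge to a vector with at most one zero entry. Then their central configurations with \(\omega=1\) stay bounded and away from collisions.
\end{lemma}

\begin{proof}
Normalize instead so that the smallest distance is \(1\). The accelerations \(-\omega^2q_i\) are then bounded, and so is \(\omega\).

Suppose that \(\omega\to0\). The bodies at bounded distance from a closest pair then have equal limiting accelerations. These vanish, because their mass-weighted sum does. If at least two of these bodies keep positive mass, an extreme point among them has nonzero acceleration. Otherwise the massless body has. Hence \(\omega\) is bounded below, and the positions are bounded.
\end{proof}

\begin{proposition}\label{prop:static}
\textup{(i)} Two masses satisfy \textup{(C\(_s\))} unless their ratio lies in a finite set, which is empty for \(s\le1\).

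\textup{(ii)} If \(m\) satisfies \textup{(C\(_{s+1}\))}, then \((m,\eps)\) satisfies \textup{(C\(_s\))} for all small \(\eps>0\).
\end{proposition}

\begin{proof}
(i) Take \(\omega=1\). At the three collinear libration points the eigenvalues have opposite signs. At the triangular points they are \(\frac32\bigl(1\pm\sqrt{1-3\theta}\bigr)\), where \(\theta=m_1m_2/(m_1+m_2)^2\le\frac14\) \citep{MeyerHall}. These are distinct and positive, and their ratio is strictly monotone in \(\theta\).

(ii) By (i), we need only consider subsets containing body \(0\) and at least two heavy bodies. By Lemma~\ref{lem:compact}, their central configurations converge to a heavy central configuration together with a critical point \(a_0\) of its \(\Omega\). At \(\eps=0\) the Jacobian of the equations is block triangular, and its kernel consists of rotations. So for small \(\eps\) the configurations are nondegenerate and lie on finitely many branches analytic at \(\eps=0\).

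\emph{Hessians.} The critical points of the new amended potential stay bounded and away from the heavy bodies. Those that stay away from \(a_0\) converge, with their Hessians, to critical points of the old one.

Near \(a_0\), the new potential is \(\eps/|q-a_0|\) plus a function with a critical point exactly at \(a_0\). The Hessian of that function tends to an invertible matrix \(H\). A critical point tending to \(a_0\) therefore has \(q-a_0=\eps^{1/3}(\xi+o(1))\) with \(H\xi=\xi/|\xi|^3\). Thus \(h=|\xi|^{-3}\) is an eigenvalue of \(H\). If \(h'\) is the other, the limiting Hessian has eigenvalues \((3h,h'-h)\in\cH_s\).

\emph{Balances.} Suppose that balances exist for arbitrarily small \(\eps\). By semialgebraic selection we may fix a branch and a set \(Z\), and take \(\gamma,\lambda,\varrho_j\) to be Puiseux series in \(\eps\). We scale \(\gamma\) to have a finite nonzero limit, and choose the \(v_j\) analytic at \(\eps=0\). Put \(w_j=m_j/\varrho_j^3\). At most two \(\varrho_j\) tend to zero, since any three \(v_j\) are independent.

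If none does, the limit is a balance of heavy bodies, which is excluded.

If \(\varrho_j\to0\) for a heavy \(j\), the middle equation of \eqref{eq:balance} forces a second \(\varrho_i\to0\). Then \(\lambda\gamma=w_iv_i+w_jv_j+O(1)\) is unbounded. The limit of \(\gamma\) thus lies in the span of \(v_i,v_j\) and is orthogonal to both. This is impossible, as \(v_i\cdot v_j\ne0\).

Finally, let only \(\varrho_0\) tend to zero. Differentiate the middle equation of \eqref{eq:balance} in \(\eps\). Since \(\lambda\gamma\cdot\gamma\equiv0\), we have \(\lambda\gamma\cdot\gamma'=0\), and so
\[
 \frac1{\varrho_0}=\sum_jw_j\,v_j'\cdot\gamma=w_0\,v_0'\cdot\gamma+O(1).
\]
Thus \(w_0\) is unbounded. Then \(\lambda\gamma=w_0v_0+O(1)\) and \(\lambda\asymp w_0\). Since \(v_0'\cdot v_0=0\), it follows that \(w_0v_0'\cdot\gamma=O(1)\), a contradiction.
\end{proof}

\section{The restricted problem over a differential field}\label{sec:restricted}

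\begin{theorem}\label{thm:restricted}
Assume that the primaries admit no balance. Let \(E\supset\C\) be a differential field of functions meromorphic on a disc, and let \(q(t)\) be a complex solution of \eqref{eq:restricted} on that disc. Suppose that \(G(q(t))\) satisfies a linear differential equation over \(E\), homogeneous or not. Then the distances \(r_j(t)\) are algebraic over \(E\). If \(k\ge2\), so are the coordinates of \(q(t)\).
\end{theorem}

For \(E=\C\) and \(k\ge2\), the conclusion is that \(q\) is constant. Throughout this section we rescale so that \(\omega=1\). We write \(s_j=r_j^2\), \(w_j=m_j/r_j^3\) and \(F=E(q,\dot q,r_1,\ldots,r_k)\).

\subsection{Two kinds of valuation}

Valuations are trivial on \(\C\) and are written multiplicatively. The word ``bounded'' and the symbols \(O\), \(o\), \(\sim\), \(\asymp\), \(\to\) refer to the valuation, and limits lie in the algebraic closure of its residue field. Call a valuation \emph{slow} if \(\dot f=O(f)\) for all \(f\). Call it \emph{of power type} if there is an element \(t\to0\) such that
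\[
 f\asymp t^b\quad\Longrightarrow\quad \dot f=(b+o(1))f/t.
\]
In the second case, leading terms are differentiated as for Puiseux series in time.

\begin{lemma}\label{lem:types}
Let a discrete valuation of \(F\) be trivial on a differential subfield \(K_0\). Let \(\pi,y_1,\ldots,y_p\) be a transcendence basis over \(K_0\), where \(\pi\to0\) and the \(y_i\) have algebraically independent residues over \(K_0\). Suppose that, for each \(i\), either \(|\dot y_i|\le1\) or \(|\dot y_i|<|\dot\pi/\pi|\). Then the valuation is slow or of power type.
\end{lemma}

\begin{proof}
Expand \(f\asymp\pi^\alpha\) as a Puiseux series in \(\pi\) with coefficients algebraic over \(K_0(y)\). The chain rule gives
\[
 \dot f/f=(\alpha+o(1))\,\dot\pi/\pi+O\bigl(\max(1,|\dot y_i|)\bigr).
\]
If \(\dot\pi/\pi\) is bounded, the valuation is slow. Otherwise \(\pi/\dot\pi\asymp\pi^a\) with \(a>0\), and we take \(t=\pi/(a\dot\pi)\).
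\end{proof}

\subsection{Excluding the zeros of a distance}

\begin{lemma}\label{lem:zeros}
Let \(k\ge2\). A valuation for which some \(r_j\to0\) cannot be slow. Nor can it be of power type with \(G\) bounded.
\end{lemma}

\begin{proof}
Let \(Z\) be the set of \(j\) with \(r_j\to0\). We use
\begin{equation}\label{eq:polar}
 2(q-a_i)\cdot(q-a_j)=s_i+s_j-d_{ij}^2.
\end{equation}
The \(s_j\) are affine functions of \(x,y,q\cdot q\). Three of them cannot tend to zero if the primaries are collinear, since their second divided difference along the line is \(1\). Three that belong to noncollinear primaries determine \(q\) up to reflection. Hence, if \(|Z|\ge3\), then \(q\) tends to a point \(q_0\in\C^3\), and the vectors \(v_j=q_0-a_j\), \(j\in Z\), are as in \eqref{eq:balance}.

Suppose that the smallest \(|r_j|\) is attained at least three times. Write \(q-q_0\sim\pi\gamma\), with \(\pi\to0\) and \(\gamma\ne0\). At most two \(v_j\) are orthogonal to \(\gamma\), and these would give smaller distances. So none is, and
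\begin{equation}\label{eq:triple}
 r_j\sim\varrho_j\pi^{1/2},\qquad \varrho_j^2=2v_j\cdot\gamma\ne0\qquad(j\in Z).
\end{equation}
A balance over an extension of \(\C\) would give one over \(\C\), by the Nullstellensatz.

When \(Z=\{1,2\}\) we use coordinates in which \(a_1=(-d/2,0,0)\) and \(a_2=(d/2,0,0)\). Then \(x\to0\), and \(\zeta_\pm=y\pm\ii z\) satisfy \(\zeta_+\zeta_-\to-d^2/4\). If \(q\) is unbounded, so is \(y\), and
\begin{equation}\label{eq:pair}
\begin{split}
 \ddot x-2\dot y&=-(w_1+w_2)x+\tfrac d2(w_2-w_1)+O(1),\\
 \ddot y+2\dot x&=-(w_1+w_2+O(1))\,y.
\end{split}
\end{equation}

\emph{Slow valuations.} Suppose first that \(q\) is bounded. Then \(\sum w_j(q-a_j)\) is bounded. If \(q\to a_i\), then \(w_i^2s_i=m_i^2/r_i^4\) is bounded, which is false. Otherwise the largest terms must cancel, so there are at least four of them. By \eqref{eq:triple}, \(\sum m_jv_j/\varrho_j^3=0\). Taking the product with \(\gamma\) shows that this is a balance with \(\lambda=0\).

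If \(q\) is unbounded, so is \((x,y)\), and the horizontal equations give \(\sum w_j=o(\max|w_j|)\). Hence \(Z=\{1,2\}\), say, and \(w_2\sim-w_1\). By \eqref{eq:pair}, \(w_1=O(y)\). On the other hand, \(\dot q\cdot\dot q=\dot x^2+\dot\zeta_+\dot\zeta_-\) is bounded, so the Jacobi integral gives \(y^2=O(1/r_1)\). These two estimates are incompatible.

\emph{Power type, \(q\) bounded.} Now \(V\) is bounded, so the smallest \(|r_j|\) is attained at least twice.

If it is attained three times, apply \eqref{eq:triple} with \(\pi=t^b\). Boundedness of \(V\) gives \(\sum m_j/\varrho_j=0\), and the equation of motion gives
\[
 b(b-1)\gamma\,t^{b-2}+o(t^{b-2})
 =-\Bigl(\sum m_jv_j/\varrho_j^3+o(1)\Bigr)t^{-3b/2}.
\]
This is impossible for \(b<4/5\), and it yields a balance for \(b\ge4/5\).

If it is attained exactly twice, let \(r_1\asymp t^a\) and \(r_2\sim-\rho r_1\), where \(\rho=m_2/m_1\). Then \(w_2\sim-w_1/\rho^2\). Let \(M\) be the larger of \(t^{2a-2}\) and \(t^{-3a}\). We have \(\dot q=o(1/t)=o(M)\), and \(\dot q\cdot\dot q\) is bounded. Hence \eqref{eq:polar} gives
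\[
 \ddot s_1=d_{12}^2w_2+o(M),\qquad \ddot s_2=d_{12}^2w_1+o(M).
\]
As \(s_2-\rho^2s_1=o(t^{2a})\), we obtain \(2d_{12}^2w_1=o(M)\). So \(a<2/5\), and \(\ddot s_1=o(t^{2a-2})\). This contradicts \(\ddot s_1\sim2a(2a-1)s_1/t^2\).

\emph{Power type, \(q\) unbounded, \(Z=\{1,2\}\).} Let \(y\asymp t^{-l}\) with \(l>0\). Then \(\zeta_\pm\) have orders \(l\) and \(-l\), and the Jacobi integral reads
\[
 \frac{l^2d^2}{4t^2}\sim\dot q\cdot\dot q\sim-z^2\sim y^2.
\]
Thus \(l=1\) and \(y\sim\pm d/(2t)\). Equations \eqref{eq:pair} now give \(w_1+w_2\sim-2/t^2\) and \(w_2-w_1\sim\pm2/t^2\). One of \(w_1,w_2\) is therefore \(\asymp t^{-2}\), and the other is smaller. So \(V\asymp t^{-2/3}\). The other term of \(G\) is an affine function of \(y\) plus a bounded quantity, so it is bounded or \(\asymp t^{-1}\). Hence \(G\) is unbounded.

\emph{Power type, \(q\) unbounded, \(Z=\{i\}\).} Drop the index \(i\) from \(m,r,s,w\). Rotate so that \(a_i=(b,0,0)\), and let \((x,y,z)\) now denote \(q-a_i\). Since \(G=m/r+bx+O(1)\), we have \(b\ne0\) and \(bx\sim-m/r\). Let \(r\asymp t^a\). The horizontal equations are
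\begin{equation}\label{eq:single}
 \ddot x-2\dot y=-(w+O(1))x,\qquad
 \ddot y+2\dot x=-(w+O(1))y+O(1).
\end{equation}
If \(y\) were larger than \(x/t\), the first would make \(w\) larger than \(t^{-2}\), contradicting the second. So \(\beta=\lim ty/x\) and \(\kappa=\lim wt^2\) are finite, and
\[
 (a+1)(a+2\beta)=-\kappa,\qquad
 \beta\bigl((a+1)(a+2)+\kappa\bigr)=0.
\]
These exclude \(\kappa=0\). Hence \(a=2/3\), and \((\beta,\kappa)\) is \((0,-10/9)\) or \((1,-40/9)\).

Let \(v=\dot q+J(q-a_i)\) be the inertial velocity relative to \(a_i\). The relative acceleration is \(-w(q-a_i)+a_i+f\), where \(f=-\sum_{j\ne i}w_j(q-a_j)\). Therefore
\[
 \tfrac12\ddot s=v\cdot v-\frac mr+bx+O(1),\qquad
 \tfrac12\frac{d}{dt}(v\cdot v)=\frac{d}{dt}\frac mr+b(\dot x-y)+v\cdot f.
\]
Here \(v\cdot(q-a_j)=\frac12\dot s_j+O(\max(|x|,|y|))\). If \(\beta=1\), then \(x\) and \(y\) are unbounded of different orders, so \(w_j\to0\) for all \(j\ne i\). In both cases \(v\cdot f=o(t^{-5/3})\). Since \(m/r+bx\) is bounded, we get
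\[
 \tfrac12\dddot s=2b(\dot x-y)+o(t^{-5/3}).
\]
Dividing by \(s/t^3\) gives \(-\frac4{27}=2(\frac23+\beta)\kappa\). The right side equals \(-\frac{40}{27}\) or \(-\frac{400}{27}\). This contradiction finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:restricted}}

Let \(k=1\), and suppose that \(r=r_1\) is transcendental over \(E\). Kepler's integrals give \((r\dot r)^2=c_1r^2+2m_1r+c_2\) with constants \(c_1,c_2\). A zero of \(r\) on the curve with function field \(E(r,\dot r)\) is therefore of power type. At this zero the successive derivatives of \(G\sim m_1/r\) have poles of strictly increasing order. They cannot satisfy a linear relation over \(E\).

Now let \(k\ge2\), and put \(L=E(G,\dot G,\ddot G,\ldots)\).

\medskip\noindent\emph{Step 1: the distances are algebraic over \(L\).}
Suppose not. For this step, adjoin the algebraic closure of \(L\) to all fields, and put \(K=L(q,r_1,\ldots,r_k)\). Let \(Y\subset\mathbb P^3\) be the Zariski closure over \(L\) of \([1:x:y:q\cdot q]\). It is a curve or a surface, because \(G\in L\). All valuations in this step are trivial on \(L\).

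We first note that no such valuation can satisfy
\begin{equation}\label{eq:star}
 q,\dot q\text{ bounded},\qquad \varrho:=\min|r_j|<1,\qquad
 |\nabla V\cdot\nabla V|=\varrho^{-6}.
\end{equation}
Indeed, \(\ddot G=\nabla V\cdot\nabla V+O(\varrho^{-5})\) would then be unbounded.

\emph{Suppose that \(Y\) is a curve.} If \(F\) is algebraic over \(K\), take a zero of a transcendental \(r_j\). Lemmas~\ref{lem:types} and~\ref{lem:zeros} give a contradiction.

Otherwise choose \(\theta\in K\) transcendental over \(L\). Then \(\dot q\equiv\dot\theta\,q'\) modulo \(K^3\), where \(q'=dq/d\theta\), and \(\dot\theta\) is transcendental over \(K\). Consider the Jacobi integral, and the vector product of the equation of motion with \(q'\). Their coefficients of \(\dot\theta^2\) give \(q'\cdot q'=0\) and \(q'\times q''=0\). So the curve is a straight line with a null direction \(\gamma\). We take \(\theta\) to be an affine parameter on it.

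The \(s_j\) are affine in \(\theta\), and one of them has a zero. Let \(Z\) index those vanishing there, and put \(\varrho_j^2=2v_j\cdot\gamma\), where \(v_j\) is the value of \(q-a_j\) at the zero. Since \(G\) is constant on the line, \(\sum m_j/\varrho_j=0\) for the appropriate signs. Thus \(\sum m_jv_j/\varrho_j^3\) is orthogonal to \(\gamma\). If it were null, it would be parallel to \(\gamma\) and give a balance. So it is not null. Extending the valuation at the zero so that \(|\dot\theta|=1\) gives \eqref{eq:star}.

\emph{Suppose that \(Y\) is a surface with a finite point on some plane \(s_j=0\).} Then it contains a curve of such points. Take a valuation of \(K\) centered at the generic point of this curve. As \(G\) is bounded, a second distance vanishes there. The curve is therefore a line \(s_1=s_2=0\), say, no third distance vanishes on it, and \(s_2\asymp s_1\).

In the coordinates of \eqref{eq:pair}, \(y\) has transcendental residue and \(z\) is a unit. So \(s_1,s_2,y\) are local coordinates for \(q\). In them, the coefficient of \(\dot y^2\) in \(\dot q\cdot\dot q\) is \(1+y^2/z^2\sim-d^2/(4z^2)\), a unit. Also \(\dot s_2=O(\dot s_1)+o(\dot y)+o(1)\), by the chain rule. The Jacobi integral now shows that \(\dot y\) is algebraic over \(K(\dot s_1)\), and that
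\[
 |\dot y|,\ |\dot s_2|\le\max(1,|\dot s_1|)
\]
for every extension of the valuation to \(F\). If \(\dot s_1\) is algebraic over \(K\), apply Lemmas~\ref{lem:types} and~\ref{lem:zeros} with \(\pi=s_1\). Otherwise extend the valuation so that \(|\dot s_1|=1\). Since \(\nabla V\cdot\nabla V\sim-d^2w_1w_2\), this gives \eqref{eq:star}.

\emph{Suppose that \(Y\) is a surface with no such point.} We claim that \(F\) is algebraic over \(K\). If not, some valuation trivial on \(K\) makes \(\dot q\) unbounded. Let \(\gamma\) be its leading coefficient. The leading terms of the Jacobi integral and of the \(G^{(n)}\in L\) show that \(\gamma\) is null and that \(G\) is constant on the line \(q+\theta\gamma\). This line therefore lies in the surface.

The \(s_j\) are affine on the line and have no zero, so they are constant. Thus \(\gamma\) is orthogonal to every \(q-a_j\). The plane \(\gamma^\perp\) contains only one real direction. So the primaries are collinear, and the surface is the set where the squared distance to their line vanishes. That set contains the \(a_j\), a contradiction. The claim follows.

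Now take a zero divisor of a transcendental \(r_i\) on the normalization of \(Y\) in \(F\). It lies over the line at infinity of the plane \(s_i=0\). Write \(q-a_i=x\,(1,y_1,z_1)\). Then \(\pi=1/x\to0\), the residue of \(y_1\) is transcendental, and \(1+y_1^2+z_1^2=s_i/x^2\). Put \(\nu=\max(1,|\dot\pi/\pi|,|\dot y_1|)\), which bounds all logarithmic derivatives. Direct substitution gives
\[
 \frac{\dot q\cdot\dot q}{x^2}=\frac{\dot y_1^2}{1+y_1^2}+o(\nu^2).
\]
The left side is bounded, by the Jacobi integral. Hence \(|\dot y_1|\le1\) or \(|\dot y_1|<|\dot\pi/\pi|\). Lemmas~\ref{lem:types} and~\ref{lem:zeros} again give a contradiction.

\medskip\noindent\emph{Step 2: \(q\) is algebraic over any differential field over which the distances are.}
This is clear if the primaries are not collinear. Suppose that they lie on the \(x\)-axis. Then \(x\) and \(p=y^2+z^2\) are algebraic, and the \(x\)-equation shows that \(\dot y\) is algebraic. Multiply the Jacobi integral by \(z^2=p-y^2\), and use \(z\dot z=\dot p/2-y\dot y\). The result is a monic quartic equation for \(y\). In particular, \(F\) is algebraic over \(L\).

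\medskip\noindent\emph{Step 3: descent to \(E\).}
By hypothesis, \(L\) is generated over \(E\) by a vector \(g=(G,\ldots,G^{(n-1)})\) whose derivative is an affine function of \(g\). Apply Noether normalization to the projective closure of the locus of \(g\). This gives a transcendence basis \(y_0,\ldots,y_p\) of affine functions of \(g\), such that \(\max(1,\|g\|)=\max(1,\|y\|)\) for every valuation trivial on \(E\). Hence \(G\) and the \(\dot y_i\) are \(O(\max(1,\|y\|))\).

If some \(r_j\) is transcendental over \(E\), it has a zero divisor on the normalization of \(\mathbb P^{p+1}\) in \(F\). Over the hyperplane at infinity, the valuation is slow: use the basis \(1/y_0\), \(y_i/y_0\). Over any other hypersurface, \(G\) and the \(\dot y_i\) are bounded, and Lemma~\ref{lem:types} applies with \(\pi\) the equation of the hypersurface. Both cases contradict Lemma~\ref{lem:zeros}. Step 2 completes the proof. \qed

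\section{Clusters and their limits}\label{sec:clusters}

From now on \(m\) satisfies (A), (B) and (C\(_0\)), and asymptotic symbols have their usual meaning. We consider a sequence of mass vectors tending to \((m,0)\), a fixed partition, and solutions with constant \(I\). Their initial states are within \(o(1)\) of real states that have bounded velocities and all pair distances at least \(1\). We pass to subsequences freely.

\subsection{Normalized scalar products}

Two bodies of a block belong to the same \emph{cluster} if their initial distance is bounded. A pair \(e=\{i,j\}\) is \emph{internal} if it lies in one cluster, and \emph{external} otherwise. Put \(R_e=1\) for an internal pair. For an external pair, let \(R_e\to\infty\) be the initial Hermitian distance between the centers of mass of the two clusters. Write \(q_e=q_i-q_j\) and \(\hat u_e=R_e/r_e\). The pair contributes \(\mu_e\hat u_e\) to \(U\), where
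\[
 \mu_e=m_im_j/R_e
\]
is its \emph{size}.

For pairs \(e,f\) in one block, let \(R_{ef}\) be the largest \(R_g\) among the pairs formed from their bodies. Let \(\Gamma\) be the vector with entries
\[
 q_e\cdot q_f/R_{ef}^2,\qquad \dot q_e\cdot q_f/R_{ef}^2,\qquad
 \dot q_e\cdot\dot q_f/R_{ef}^2.
\]
For \(v=q_f\) or \(\dot q_f\), Newton's equations give
\begin{equation}\label{eq:gram}
 \frac{\ddot q_e\cdot v}{R_{ef}^2}
 =\sum_{i\in e}\ \sum_{g=\{i,l\}}\pm\,m_l\,c_{efg}\,\hat u_g^3\,
   \frac{q_g\cdot v}{R_{gf}^2},\qquad
 c_{efg}=\frac{R_{gf}^2}{R_g^3R_{ef}^2}=O(R_g^{-1}).
\end{equation}
The last bound follows from \(R_{gf}=O(\max(R_g,R_{ef}))\). Thus \(\Gamma\) and the \(\hat u_e\) satisfy a polynomial differential system with convergent coefficients. In the limit system, external pairs and body \(0\) exert no force.

\begin{lemma}\label{lem:constant}
A solution of the limit system that is bounded on a half-plane and has constant \(\hat u_e\) is constant. The same holds for the subsystem of a cluster, or of its heavy part.
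\end{lemma}

\begin{proof}
By polarization, the entries \(q_e\cdot q_f/R_{ef}^2\) are constant. By \eqref{eq:gram}, so are the \(\ddot q_e\cdot q_f/R_{ef}^2\). Differentiating the former twice shows that the entries \(\dot q_e\cdot\dot q_f/R_{ef}^2\) are constant. The remaining entries then have constant derivative and are bounded.
\end{proof}

Suppose that the internal entries of a cluster are within \(\delta\) of those of a relative equilibrium. The relative position and velocity of one of its pairs span a nondegenerate plane. Gram--Schmidt orthogonalization then gives a complex orthonormal \emph{body frame}. In this frame the state of the cluster is within \(O(\sqrt\delta)\) of the real relative equilibrium, since the squares of its vertical components are \(O(\delta)\).

A vector whose products with that position, that velocity and itself are \(O(R^2)\) has components \(O(R^2)\) in the body frame. In particular, while \(\Gamma\) and the \(\hat u_e\) are bounded, an external pair \(g=\{i,l\}\) gives body \(i\) an acceleration \(O(m_l/R_g)\) in this frame.

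\subsection{No distance varies in the limit}

Let \(t^*\) be a sequence of complex times such that \(\Gamma(t^*+t)\) and the \(\hat u_e(t^*+t)\) converge on a disc \(\Delta\) about \(0\). Assume that the internal state of each cluster converges on \(\Delta\) after a constant complex rotation. Assume that the limit of its heavy part is a real relative equilibrium, if that part has at least two bodies. Finally, assume one of the following.
\begin{itemize}
\item[(a)] \(t^*=0\).
\item[(b)] The initial state of each cluster with at least two bodies converges to a relative equilibrium. The limit of \(\Gamma(t^*+t)\) extends boundedly to a half-plane meeting \(\Delta\). As the distance from its boundary grows, this limit tends exponentially to \(\Gamma^0=\lim\Gamma(0)\).
\end{itemize}
Call a pair \emph{active} if the limit of \(\hat u_e\) is not constant.

If body \(0\) shares a cluster with heavy bodies, its limit \(q(t)\) solves the restricted problem. If its internal pairs are inactive, the whole cluster converges to a real relative equilibrium. In case (b) this follows from Lemma~\ref{lem:constant}. In case (a) it follows from Theorem~\ref{thm:restricted} with \(E=\C\), or directly if there is one primary.

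\begin{proposition}\label{prop:inactive}
Under these assumptions no pair is active.
\end{proposition}

\begin{proof}
Suppose otherwise, and let \(\mu\) be the largest size of an active pair. Heavy internal pairs are inactive, so \(\mu\to0\). Put \(\kappa_e=\lim\mu_e/\mu\), and call \(e\) \emph{large} if \(\kappa_e=\infty\). Large pairs are inactive.

If body \(0\) shares a cluster with heavy bodies and \(\eps=O(\mu)\), we \emph{set it aside} and put \(\kappa_0=\lim\eps/\mu\). Otherwise we put \(\kappa_0=0\). The clusters, with a body set aside removed, are called \emph{cores}. All pairs inside a core are large. Each core \(C\) with at least two bodies converges to a relative equilibrium, with angular velocity \(\omega_C\). External pairs of a body set aside have \(\kappa_e=0\). Write \(\partial=d/dt\).

\medskip\noindent\emph{Step 1: the external terms.}
Let \(Q_C\) be the center of mass of a core, and put \(x_i=q_i-Q_C\) for \(i\in C\). Consider scalar products of differences \(X=Q_C-Q_{C'}\), of the \(x_i\), and of their derivatives. Divide each by the square of the largest scale involved. In the limit we may use the rules
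\[
 \ddot X=0,\qquad \ddot x_i=-\omega_C^2x_i.
\]
The first follows from \eqref{eq:gram}. The error in the second tends to zero in the body frame of \(C\), where the other factor is \(O(R^2)\).

In case (b), boundedness on a half-plane excludes powers of \(t\). So products of two vectors \(X\) are constant, and products involving \(\dot X\) vanish. In case (a) the same is immediate. All limiting entries between cores are thus Laurent polynomials in the \(\ee^{\ii\omega_Ct}\).

Let \(e=\{i,l\}\), with \(i\in C\) and \(l\in C'\), be external with \(0<\kappa_e<\infty\). Then \(r_e^2/R_e^2\) converges to
\begin{equation}\label{eq:shat}
 \hat s_e=1+2(A_i-A_l-B),\qquad
 A_i=\lim\frac{X\cdot x_i}{R_e^2},\quad
 A_l=\lim\frac{X\cdot x_l}{R_e^2},\quad
 B=\lim\frac{x_i\cdot x_l}{R_e^2}.
\end{equation}
In case (a), \(A_i\), \(A_l\) and \(B\) vanish. In case (b) they decay into the half-plane. If one of them is nonzero, the half-plane is therefore bounded by a horizontal line. Reversing time if necessary, we take it to be a lower half-plane.

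Put \(\nu=|\omega_C|\) and \(\nu'=|\omega_{C'}|\). Then \(A_i\) is a multiple of \(\ee^{-\ii\nu t}\), and \(A_l\) is a multiple of \(\ee^{-\ii\nu't}\). The function \(B\) is a combination of \(\ee^{-\ii(\nu+\nu')t}\) and \(\ee^{-\ii|\nu-\nu'|t}\), without constant term.

Let \(\Psi=\sum\kappa_e\hat s_e^{-1/2}\), summed over these pairs. Let \(E\) be the differential field generated by the \(\ee^{\ii\omega_Ct}\) and the \(\hat s_e^{1/2}\).

\medskip\noindent\emph{Step 2: an exact identity.}
Let \(C\) be a core with at least two bodies, and let \(f_i\) be the force on \(i\in C\) from outside \(C\). Put
\[
 \cP_C=\sum_{i\in C}\dot x_i\cdot f_i,\qquad
 \cV_C=\sum_{i\in C}x_i\cdot f_i,\qquad
 W_C=U_C+\tfrac12\omega_C^2I_C.
\]
The internal energy \(h_C\) satisfies \(\dot h_C=\cP_C\), and \(\frac12\ddot I_C=U_C+2h_C+\cV_C\). Hence
\begin{equation}\label{eq:exact}
 \partial(\partial^2+\omega_C^2)U_C
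 =\partial^3W_C-\omega_C^2(2\cP_C+\partial\cV_C).
\end{equation}
Apply the operator
\[
 \Pi=\partial\,(\partial^2+1)\prod_C(\partial^2+\omega_C^2)
\]
to the constant function \(U\), and use \eqref{eq:exact}. The result is
\begin{equation}\label{eq:split}
 \mathcal A+\mathcal B=0.
\end{equation}
Here \(\mathcal A\) collects the derivatives of the \(W_C\), of the large external terms of \(U\), and of the contributions of large pairs to \(\cP_C\) and \(\cV_C\). The term \(\mathcal B\) collects the contributions of all other pairs. The quotient \(\mathcal B/\mu\) converges on \(\Delta\) to a function \(\Theta\), which we now compute.

Let \(P_C,S_C\in E\) be the limits of the contributions to \(\cP_C/\mu\) and \(\cV_C/\mu\) of the external pairs that are not large. By Step 1,
\begin{equation}\label{eq:sums}
 \sum_CP_C=\dot\Psi,\qquad
 \sum_CS_C=-\sum_e\kappa_e\hat s_e^{-3/2}(A_i-A_l-2B).
\end{equation}
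Choose primitives \(H_C\) of \(P_C\) with \(\sum H_C=\Psi\). Choose solutions \(\upsilon_C\) of
\begin{equation}\label{eq:response}
 (\partial^2+\omega_C^2)\upsilon_C=-\omega_C^2(2H_C+S_C),
\end{equation}
and put \(\Phi=\Psi+\sum\upsilon_C\). If all cores are single bodies, \(\Psi\) is constant and we put \(\Phi=\Psi\). The external pairs contribute \(\Pi\Phi\in E\) to \(\Theta\).

Suppose that body \(0\) is set aside. Let \(\omega_*\) be the angular velocity of the core of its cluster, or \(1\) if that core is a single body. In inertial coordinates, the contributions of body \(0\) to \(\cP/\eps\) and \(\cV/\eps\) of this core tend to \(\dot V-\dot q\cdot\ddot q\) and \(-V-q\cdot\ddot q\). The second formula uses the homogeneity of \(V\), and both vanish for a single primary. Moreover,
\[
 \partial(\partial^2+\omega_*^2)V
 -\omega_*^2\bigl(2\dot V-2\dot q\cdot\ddot q-\partial(V+q\cdot\ddot q)\bigr)
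 =\partial^3G.
\]
If no body is set aside, put \(\omega_*=1\). Writing \(\Pi=(\partial^2+\omega_*^2)\Pi'\), we obtain in all cases
\begin{equation}\label{eq:Theta}
 \Theta=\Pi'\bigl(\kappa_0\ddot G+(\partial^2+\omega_*^2)\Phi\bigr).
\end{equation}

\medskip\noindent\emph{Step 3: \(\Theta\) satisfies a linear equation.}
Let \(\cR\) be the polynomial ring whose variables stand for the following quantities:
\begin{itemize}
\item the masses, and the reciprocal total masses of the cores with at least two bodies;
\item the numbers \(R_e^{-1}\) and \(c_{efg}\);
\item the \(\hat u_e\) and the entries of \(\Gamma\) that involve large pairs only.
\end{itemize}
Keeping only the large pairs \(g\) in \eqref{eq:gram} defines a derivation \(\partial_0\) of \(\cR\). Along the solutions we write \(\partial=\partial_0+\partial_1\).

Let \(\cR'\subset\cR\) consist of the polynomials in which every monomial containing a function attached to body \(0\) is divisible by \(\eps\). This subring is stable under \(\partial_0\). A pair \(\{i,l\}\) that is not large contributes \(O(\mu/m_i)\) to \eqref{eq:gram}. Hence \(\partial_1Y=O(\mu)\) for \(Y\in\cR'\).

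Call \(Y\in\cR'\) \emph{inert} if \(\partial_1\partial_0^jY=o(\mu)\) for all \(j\ge0\). By Cauchy's estimates, an inert \(Y\) satisfies \(\partial^jY=\partial_0^jY+o(\mu)\) locally uniformly on \(\Delta\). The large external terms of \(U\), \(\cP_C\) and \(\cV_C\) are inert, since each is \(R_e^{-1}\) times an element of \(\cR'\).

The \(W_C\) are inert as well. Indeed, \(\partial_0^jW_C\) is the \(j\)-th derivative \(W_C^{(j)}\) for the isolated core, plus elements of \(\cR'\) multiplied by coefficients \(c_{efg}\to0\). By (C\(_0\)) and the implicit function theorem, the core with its actual masses has a relative equilibrium of angular velocity \(\omega_C\) converging to the limiting one. The differential of \(W_C\) vanishes along this orbit, and hence so does that of \(W_C^{(j)}\). The weighted gradients \(m_i^{-1}\nabla_{\dot q_i}W_C^{(j)}\) are continuous in the state and the masses up to \(\eps=0\). They therefore tend to zero along our solutions. The forces in \(\partial_1\) are \(O(\mu)\) in the body frame, which proves the assertion.

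Consequently \(\mathcal A=Y+o(\mu)\) for one fixed inert polynomial \(Y\). By \eqref{eq:split}, \(\partial_0^jY/\mu\to-\Theta^{(j)}\). Hilbert's basis theorem gives a relation
\[
 \partial_0^pY=\sum_{j<p}b_j\,\partial_0^jY,\qquad b_j\in\cR.
\]
Divide by \(\mu\) and pass to the limit. Then \(\Theta\) satisfies a monic linear differential equation whose coefficients, by Step 1, are Laurent polynomials in the \(\ee^{\ii\omega_Ct}\). In particular, \(\Theta\) is entire.

If \(\kappa_0\ne0\), this equation and \eqref{eq:Theta} give a linear equation for \(G\) over \(E\). By Theorem~\ref{thm:restricted}, \(G\) is algebraic over \(E\). So in every case \(\Theta\) is entire and algebraic over \(E\).

We now use two theorems of \citet{RittA,RittB} on exponential sums, that is, finite sums \(\sum c_j\ee^{\lambda_jt}\) with constant \(c_j\). An entire root of a monic polynomial whose coefficients are exponential sums is an exponential sum. So is an entire quotient of two exponential sums. After multiplying \(\Theta\) by the leading coefficient of its algebraic equation, these show that \(\Theta\) is an exponential sum. Integrating \eqref{eq:Theta}, we find
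\begin{equation}\label{eq:final}
 \kappa_0\ddot G+(\partial^2+\omega_*^2)\Phi=p(t),
\end{equation}
where \(p\) is an exponential polynomial, meaning that its coefficients may be polynomials in \(t\).

\medskip\noindent\emph{Step 4: comparing the two ends.}
We show that no pair occurring in \(\Psi\) is active. This is clear in case (a). In case (b), the zeros of the \(\hat s_e\) form a discrete subset of a horizontal strip. Continue \eqref{eq:final} across the strip along a path avoiding them.

Let \(\cD_\pm\) be the ring of functions that, for \(\pm\operatorname{Im}t\) large, are finite sums of terms of the following form: an exponential \(\ee^{\lambda t}\) times a convergent power series in finitely many \(\ee^{\pm\ii\nu t}\), \(\nu>0\). Factoring out the dominant term of \(\hat s_e\) shows that \(\hat s_e^{\pm1/2}\) lies in both rings. Linear equations with constant coefficients can be solved term by term in \(\cD_\pm[t]\). Expansions in this ring are unique, as one sees from their asymptotics on a generic ray. In particular, \(t\) is transcendental over \(\cD_\pm\). For \(f\in\cD_\pm[t]\), let \([f]_\pm\) be the polynomial that multiplies \(\ee^{0t}\).

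The \([P_C]_\pm\) and \([S_C]_\pm\) are constants, so \([H_C]_\pm\) has degree at most one. Equation \eqref{eq:response} gives \([\upsilon_C]_\pm=-2[H_C]_\pm-[S_C]_\pm\).

We claim that \([\sum S_C]_\pm=0\). In \eqref{eq:sums} this is clear at the lower end, and at both ends for inactive pairs. For an active pair it suffices to show that \(B=O(\hat s_e)\) at the upper end, since the term then decays. The highest frequency of \(B\) can cancel in \eqref{eq:shat} only if it is \(|\nu-\nu'|=\min(\nu,\nu')\). In that event \(\hat s_e-1\) is a nonzero multiple of the exponential with the higher frequency \(\max(\nu,\nu')\). This proves the claim, and it follows that
\[
 [\Phi]_\pm=-[\Psi]_\pm.
\]

If \(\kappa_0\ne0\), then \eqref{eq:final} places \(G\) in \(\cD_\pm[t]\). Being algebraic over \(E\), it lies in \(\cD_\pm\), and so \([\ddot G]_\pm=0\). Since \([p]_+=[p]_-\), equation \eqref{eq:final} yields \([\Psi]_+=[\Psi]_-\) in all cases. Now \(\hat s_e^{-1/2}\) tends to \(1\) at the lower end, while for an active pair it tends to \(0\) at the upper end. Thus
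\[
 0=[\Psi]_--[\Psi]_+=\sum_{e\text{ active in }\Psi}\kappa_e.
\]
All these \(\kappa_e\) are positive, so the sum is empty.

\medskip\noindent\emph{Step 5: conclusion.}
An active pair of size \(\mu\) must therefore be internal and contain body \(0\). Hence \(\kappa_0\ne0\). All the \(\hat s_e\) in \(\Psi\) equal \(1\), so \(\Phi\) is an exponential polynomial. By \eqref{eq:final}, so is \(G\). Theorem~\ref{thm:restricted}, with \(E=\C\), now says that the distances of body \(0\) in its cluster are constant. This is the desired contradiction.
\end{proof}

\section{Continuation to complex time and the main theorem}\label{sec:main}

Suppose that Theorem~\ref{thm:extension} is false. Then (A) or (B) fails, for a fixed partition, along a sequence of masses tending to \((m,0)\). Splitting a rigid block into single bodies preserves the constancy of \(I\). We may therefore assume that no block with at least two bodies is rigid.

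\subsection{Choice of the initial state}

Suppose first that (A) fails. Rescale each real solution so that the infimum over time of its smallest pair distance is \(1\).

\begin{lemma}\label{lem:local}
The velocities are uniformly bounded. For every sequence of initial times, each cluster with at least two bodies converges, along a subsequence, to a relative equilibrium.
\end{lemma}

\begin{proof}
Since \(2\cK=U=O(1)\), the heavy velocities are bounded. Suppose that body \(0\) has a large speed \(v\) at some time. As long as its velocity has changed by less than \(v/4\), it moves in the original direction at rate at least \(v/2\) relative to every heavy body. All distances are at least \(1\), so the total change of its velocity is \(O(1/v)\). It therefore escapes, contrary to the constancy of \(I\).

The heavy parts of the clusters converge to a real solution of a block system with masses \(m\). Its potential is constant, so it exists for all time. It satisfies \(2\cK\le U\), since only nonnegative kinetic energy is lost in the limit. By \eqref{eq:LJ} its moment of inertia is nonnegative and concave on \(\R\), hence constant. By (A), it is rigid. Proposition~\ref{prop:inactive}, in case (a), now takes care of body \(0\).
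\end{proof}

A distant body on the rotation axis of a cluster need not feel the rotation. The next lemma avoids this situation.

\begin{lemma}\label{lem:axis}
The initial times can be chosen so that some cluster \(C\) with at least two bodies has one of the following properties:
\begin{enumerate}
\item[\textup{(i)}] \(C\) is a whole block;
\item[\textup{(ii)}] the limiting direction from \(C\) to some other body of its block is not along the rotation axis of \(C\).
\end{enumerate}
\end{lemma}

\begin{proof}
Start at times when the smallest distance is at most \(2\), and let \(C\) be a cluster with at least two bodies. Assume that it is not a whole block. Let \(\mathbf c\) be its internal angular momentum. If \(C\) has only one heavy body, divide \(\mathbf c\) by the reduced mass. For the other bodies \(l\) of the block, let \(D_l\) be the distance to the center of \(C\).

Consider the maximal time interval about \(0\) on which
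\[
 |\mathbf c(t)-\mathbf c(0)|\le|\mathbf c(0)|/10,\qquad
 \operatorname{diam}C\le D,\qquad \min D_l\ge D'.
\]
By Lemma~\ref{lem:compact}, the limiting relative equilibria have bounded ratios of distances. Those of \(C\) with such angular momentum also have bounded diameter. Fix \(D\) large, and then \(D'\) much larger. Lemma~\ref{lem:local} shows that, uniformly on this interval, \(\operatorname{diam}C<D\), \(\min D_l\to\infty\), and \(C\) is near a relative equilibrium with axis \(\mathbf c\).

If some body \(l\) is ever seen from \(C\) at an angle of at least \(\pi/8\) from this axis, choose that time, and (ii) holds. Suppose that this does not happen. Call \(\mathbf c(0)\) vertical. The other bodies then form two fixed sets, above and below \(C\), within an angle \(\pi/4\) of the vertical.

The vertical momentum of the upper set is bounded. Its derivative is at most \(-c\sum m_l/D_l^2\), summed over that set, for some \(c>0\). The lower set behaves symmetrically. Hence \(\int\sum_lm_lD_l^{-2}\,dt=O(1)\). The tidal torque satisfies \(\dot{\mathbf c}=O(\sum_lm_lD_l^{-3})\), so \(\mathbf c\) changes by \(o(1)\). The interval is therefore all of \(\R\). But then the height of the center of mass of a nonempty upper or lower set is bounded on \(\R\) and strictly concave or convex. This is impossible.
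\end{proof}

Suppose instead that (B) fails. Take a real rigid state at which it fails, rescaled so that its smallest pair distance is \(1\). Choose a nonrigid complex solution with constant \(I\) starting within \(\eps\) of it. By Lemma~\ref{lem:compact}, each block either is one cluster or dissolves into single bodies. So the velocities are bounded, the clusters with at least two bodies converge to relative equilibria, and property (i) holds.

In both cases we now replace the sequence by a curve. Constancy of \(I\), and rigidity of a block, mean that all successive Lie derivatives of certain functions vanish at the initial state. These derivatives are polynomials in the masses, the state and the \(r_{ij}^{-1}\). By Hilbert's basis theorem, both conditions are semialgebraic.

Along a subsequence, the following data converge: the masses, the velocities, the internal states of the clusters, the numbers \(R_e^{-1}\), and the vectors \(q_e/R_e\). The curve selection lemma \citep{BCR} gives a semialgebraic family with the same limits, depending on a parameter \(\tau\to0^+\). Along this family \(I\) is constant and no block with at least two bodies is rigid. Every real semialgebraic function of \(\tau\) is eventually zero or asymptotic to a nonzero multiple of a power of \(\tau\).

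\subsection{The first change of a distance}

Put \(\Lambda=\log(1/\tau)\) and \(\Gamma^0=\lim\Gamma(0)\). The vector \(\Gamma^0\) is an equilibrium of the limit system. Using the maximum norm, let
\[
 M(\rho)=\max_{|t|\le\rho}\|\Gamma(t)-\Gamma^0\|.
\]
Fix a small \(\delta>0\), and let \(T\le\infty\) be the first radius at which \(M(T)=\delta\). The solution is holomorphic up to that radius, because Newton's equations are linear in the positions once the \(\hat u_e\) are known.

The coefficients in \eqref{eq:gram} and the initial data converge at a power rate in \(\tau\). So Gronwall's inequality gives
\begin{equation}\label{eq:inner}
 M(c\Lambda)\le\ee^{-c\Lambda}
\end{equation}
for every sufficiently small fixed \(c>0\), once \(\tau\) is small.

\begin{lemma}\label{lem:log}
\(T=O(\Lambda)\).
\end{lemma}

\begin{proof}
Let \(C\) have property (i). Let \(\sigma\) be its state in the body frame. It satisfies an autonomous equation \(\dot\sigma=\mathcal X(\sigma)\), with the first integral \(\mathbf c\cdot\mathbf c\). Here \(\mathbf c\) is normalized as in Lemma~\ref{lem:axis}. Equilibria of \(\mathcal X\) are uniformly rotating states.

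At the limiting equilibrium, the kernel of \(d\mathcal X\) is spanned by the scaling direction. To see this, use a rotation and a scaling to remove the variation of the angular velocity vector. The horizontal variation is then trivial by (C\(_0\)), also when the limiting mass of body \(0\) is zero. The vertical variation satisfies \(\sum_jm_j(\delta z_j-\delta z_i)/r_{ij}^3=0\) for all \(i\), and so is a translation.

The differential of \(\mathbf c\cdot\mathbf c\) does not vanish on the scaling direction, but it annihilates \(\dot\sigma\). For small \(\delta\) we therefore have \(\|\dot\sigma\|\le b\|\ddot\sigma\|\) on \(|t|\le T\), with a fixed \(b\). By Cauchy's estimate, \(\|\dot\sigma(t)\|\) is at most half its maximum on the disc of radius \(2b\) about \(t\). Iterating gives \(\|\dot\sigma(0)\|=O(2^{-T/2b})\). Since \(C\) is not rigid, \(\|\dot\sigma(0)\|\) is a nonzero semialgebraic function of \(\tau\). Hence \(T=O(\Lambda)\).

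Now let \(C\) have property (ii), with the body \(l\). Take an internal pair \(e\) of \(C\), and a pair \(f\) joining \(C\) to \(l\). Put \(\phi=q_e\cdot q_f/R_f\). The vectors \(q_g/R_g\) satisfy a linear system. On \(|t|\le c\Lambda\), its coefficients are within a power of \(\tau\) of their constant limits. For small \(c\), Gronwall's inequality gives
\[
 \phi(t)=\alpha\cos(\omega_Ct+\theta)+o(1)\qquad(|t|\le c\Lambda),
\]
and \(\alpha\ne0\) by (ii).

By Hadamard's three circles theorem, \(\log\max_{|t|\le\rho}|\phi|\) is convex in \(\log\rho\). It increases by \(|\omega_C|c\Lambda/2+O(1)\) between \(\rho=c\Lambda/2\) and \(\rho=c\Lambda\). On \(|t|\le T\) it is at most \(\log R_f+O(1)=O(\Lambda)\). Hence \(\log(T/c\Lambda)\) is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
The function \(\log M\) is also convex in \(\log\rho\). From \eqref{eq:inner}, Lemma~\ref{lem:log} and the inequality \(\log(T/\rho)\ge(T-\rho)/T\), we obtain
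\begin{equation}\label{eq:decay}
 M(\rho)\le\delta\,\ee^{-c'(T-\rho)}\qquad(c\Lambda\le\rho\le T)
\end{equation}
for some \(c'>0\). Choose \(t^*\) with \(|t^*|=T\) and \(\|\Gamma(t^*)-\Gamma^0\|=\delta\).

Along a sequence \(\tau\to0\), the functions \(\Gamma(t^*+t)\) converge on a half-plane and on a disc about its boundary point \(0\). The limit is bounded on the half-plane. By \eqref{eq:decay}, it tends exponentially to \(\Gamma^0\) away from the boundary. It differs from \(\Gamma^0\) at \(0\), so it is not constant.

Express each cluster in its body frame at time \(t^*\). The heavy parts converge to a complex solution of a block system with masses \(m\), starting within \(O(\sqrt\delta)\) of a real rigid state. Its potential is constant, so its moment of inertia is a polynomial in \(t\). This polynomial is bounded on a half-plane, hence constant. If \(\delta\) was chosen small enough, (B) shows that the solution is rigid. By Lemma~\ref{lem:constant} its entries equal those of \(\Gamma^0\), so it is the real rigid solution.

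We are therefore in case (b) of Proposition~\ref{prop:inactive}, and no pair is active. By Lemma~\ref{lem:constant}, the limit of \(\Gamma(t^*+t)\) is constant. This contradiction proves the theorem.
\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two bodies satisfy (A) and (B), since \(I\) is a multiple of \(r_{12}^2\). By Proposition~\ref{prop:static}(i), they satisfy (C\(_{N-3}\)) unless their ratio lies in a finite set \(\mathcal F_N\). This set is empty for \(N=4\).

Suppose that \((m_1,\ldots,m_n)\) satisfies (A), (B) and (C\(_{N-1-n}\)), where \(n<N-1\). By Theorem~\ref{thm:extension} and Proposition~\ref{prop:static}(ii), adding any sufficiently small \(m_{n+1}\) gives masses satisfying (A), (B) and (C\(_{N-2-n}\)). We thus reach \(N-1\) masses with (A), (B) and (C\(_0\)).

A last application of Theorem~\ref{thm:extension} gives (A) for all positive mass vectors near \((m_1,\ldots,m_{N-1},0)\). For the partition with one block, (A) is Saari's conjecture in \(\R^3\).
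\end{proof}

\section{Scope and the role of the assumptions}\label{sec:scope}

\subsection{Why the masses are added one at a time}

With a single small mass, every limit consists of heavy clusters, to which the inductive hypothesis applies, and at most one massless particle. Two comparable small masses could form a cluster of their own in the tidal field of the others. Our argument does not cover that situation. The bounds on the successive masses come from compactness and are not explicit. The conjecture for arbitrary masses, and even for generic masses, is not settled here.

\subsection{Positivity and dimension}

Positivity of the masses enters the compactness arguments. It is also decisive in Step 4 of Proposition~\ref{prop:inactive}, where it prevents the interactions between distant clusters from canceling. The exclusion of balances is needed only where three or more complex distances vanish together, which cannot happen for a particle in the plane.

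Dimension three is used through the fact that a relative equilibrium is planar and has a single frequency. This underlies the identity \eqref{eq:exact} as we apply it, the body frames, and the local analysis of Section~\ref{sec:restricted}. In dimension four and higher, rigid motions may have several frequencies, and we make no claim there.

\begin{thebibliography}{99}\small

\bibitem[Albouy and Chenciner(1998)]{AlbouyChenciner}
A.~Albouy and A.~Chenciner, Le probl\`eme des \(n\) corps et les distances mutuelles, \emph{Invent. Math.} 131 (1998), 151--184.

\bibitem[Bochnak et~al.(1998)]{BCR}
J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[Diacu et~al.(2005)]{DPS}
F.~Diacu, E.~P\'erez-Chavela and M.~Santoprete, Saari's conjecture for the collinear \(n\)-body problem, \emph{Trans. Amer. Math. Soc.} 357 (2005), 4215--4223.

\bibitem[Fran\c{c}oise and Yomdin(1997)]{FrancoiseYomdin}
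J.-P.~Fran\c{c}oise and Y.~Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, \emph{J. Funct. Anal.} 146 (1997), 185--205.

\bibitem[McCord(2004)]{McCord}
C.~McCord, Saari's conjecture for the planar three-body problem with equal masses, \emph{Celestial Mech. Dynam. Astronom.} 89 (2004), 99--118.

\bibitem[Meyer and Hall(1992)]{MeyerHall}
K.~R.~Meyer and G.~R.~Hall, \emph{Introduction to Hamiltonian Dynamical Systems and the \(N\)-Body Problem}, Springer, 1992.

\bibitem[Mitra and Cao(2026)]{MitraCao}
A.~Mitra and P.~M.~Cao, Saari's conjecture for four equal masses in the plane, arXiv:2612.01111.

\bibitem[Moeckel(2005)]{Moeckel05}
R.~Moeckel, A computer-assisted proof of Saari's conjecture for the planar three-body problem, \emph{Trans. Amer. Math. Soc.} 357 (2005), 3105--3117.

\bibitem[Moeckel(2008)]{Moeckel08}
R.~Moeckel, A proof of Saari's conjecture for the three-body problem in \(\R^d\), \emph{Discrete Contin. Dyn. Syst. Ser. S} 1 (2008), 631--646.

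\bibitem[Ritt(1929a)]{RittA}
J.~F.~Ritt, Algebraic combinations of exponentials, \emph{Trans. Amer. Math. Soc.} 31 (1929), 654--679.

\bibitem[Ritt(1929b)]{RittB}
J.~F.~Ritt, On the zeros of exponential polynomials, \emph{Trans. Amer. Math. Soc.} 31 (1929), 680--686.

\bibitem[Roberts and Melanson(2007)]{RobertsMelanson}
G.~E.~Roberts and L.~Melanson, Saari's conjecture for the restricted three-body problem, \emph{Celestial Mech. Dynam. Astronom.} 97 (2007), 211--223.

\bibitem[Saari(1970)]{Saari}
D.~G.~Saari, On bounded solutions of the \(n\)-body problem, in \emph{Periodic Orbits, Stability and Resonances}, Reidel, 1970, 76--81.

\bibitem[Schmah and Stoica(2007)]{SchmahStoica}
T.~Schmah and C.~Stoica, Saari's conjecture is true for generic vector fields, \emph{Trans. Amer. Math. Soc.} 359 (2007), 4429--4448.

\bibitem[Tibboel(2022)]{Tibboel}
P.~Tibboel, A proof of Saari's conjecture, arXiv:2212.09718.

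\bibitem[Wintner(1941)]{Wintner}
A.~Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press, 1941.

\bibitem[Xia(1991)]{Xia}
Z.~Xia, Central configurations with many small masses, \emph{J. Differential Equations} 91 (1991), 168--179.

\bibitem[Zhou(2026)]{Zhou}
Q.~Zhou, Equilibrium finiteness and Saari's conjecture for the planar circular restricted \(N\)-body problem, arXiv:2611.33570.

\end{thebibliography}

\end{document}
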